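\documentclass[12pt,leqno,oneside,letterpaper]{amsart}
\usepackage[text={6.5truein,9truein},left=1truein,top=1truein]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{notation}[para]{Notation}
\newtheorem{definition}[para]{Definition}
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\numberwithin{equation}{para}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sysg}{sysg}
\DeclareMathOperator{\dist}{dist}
\newcommand\HH{{\mathbb H}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\calp{{\mathcal P}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Surface subgroups and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

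\begin{abstract}
We show that there is a universal constant $C$ such that every
finite-volume hyperbolic $3$-manifold $M$ contains a closed, immersed,
$\pi_1$-injective surface of genus at least $2$ and at most $C\vol M$.
No hypothesis is made on the injectivity radius or the spectrum of $M$.
The surface may be taken as close to totally geodesic as one likes, at
the cost of increasing $C$. The linear order of growth is optimal.
\end{abstract}

\maketitle

\section{Introduction}

A {\it surface group} will mean the fundamental group of a closed
orientable surface of genus at least $2$. If $M$ is a complete
hyperbolic $3$-manifold of finite volume, we denote by $\sysg M$ the
least genus of a surface subgroup of $\pi_1(M)$. For closed $M$ this is
the {\it systolic genus} studied in \cite{belolipetsky}. All
$3$-manifolds will be assumed orientable; the non-orientable case of our
results follows by passing to a double cover.

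Our main result bounds the systolic genus in terms of the volume alone.

\begin{theorem}\label{main}
There is a constant $C$ such that $\sysg M\le C\vol M$ for every
finite-volume hyperbolic $3$-manifold $M$.
\end{theorem}

Apart from the value of $C$, which we do not estimate, this cannot be
improved. In Section \ref{example section} we exhibit closed hyperbolic
$3$-manifolds of arbitrarily large volume for which $\sysg M/\vol M$ is
bounded away from zero.

Theorem \ref{main} is a consequence of a more geometric statement.

\begin{theorem}\label{geometric}
For every $\theta\in(0,1)$ there is a constant $C=C(\theta)$ with the
following property. Every finite-volume hyperbolic $3$-manifold $M$
admits an immersion of a closed, connected, orientable surface of genus
at least $2$ and at most $C\vol M$, whose principal curvatures are less
than $\theta$ in absolute value, and whose image lies within distance $C$
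of the thick part of $M$.
\end{theorem}

Such an immersion is $\pi_1$-injective, and the subgroup that it defines
is quasi-Fuchsian, with a constant that tends to $1$ as $\theta\to0$; see
\cite{epstein}.

The least genus of a singular surface plays a central part in the work
of Agol, Culler and Shalen relating volume to homology \cite{acs,cs}.
For example, it is shown in \cite{cs} that if $M$ is closed, $g=\sysg M$,
and $\dim H_1(M;\ZZ_2)\ge\max(3g-1,6)$, then $M$ contains an embedded
incompressible surface of genus at most $g$. Thus for a non-Haken
manifold the rank of homology gives a linear lower bound for $\sysg M$.
The rank of homology, the rank of $\pi_1(M)$ and the Heegaard genus have
long been known to be at most linear in the volume, because they can be
read off from a triangulation of the thick part; for explicit bounds on
homology see \cite{gs}. A triangulation does not display a surface
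subgroup, however.

The finiteness of $\sysg M$ is a theorem of Cooper, Long and Reid
\cite{clr} when $M$ has cusps, and of Kahn and Markovic \cite{km} when $M$
is closed. The surfaces of \cite{km} are nearly geodesic. In the cusped
case, closed quasi-Fuchsian surfaces were constructed in
\cite{mz,bc,cf}, and nearly geodesic ones by Kahn and Wright \cite{kw}.
On the quantitative side, Belolipetsky \cite{belolipetsky} bounded
$\sysg M$ from below in terms of the injectivity radius, Linowitz and
Meyer \cite{lm} studied surfaces of small genus in arithmetic manifolds,
and Luo \cite{luo} recently bounded the degrees of the covers in the
Ehrenpreis conjecture for a fixed pair of surfaces. We have not found in
the literature an upper bound for $\sysg M$ by any specified function of
the volume.

The surfaces of \cite{km} and \cite{kw} are assembled from pairs of pants
whose cuffs are long enough for exponential mixing of the frame flow to
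take effect. The genus is then exponential in the length of the cuffs,
and this length depends on $M$. Our construction is different. It uses
the invariance of the volume on the frame bundle, but neither mixing nor
ergodicity. In particular it gives a new proof that nearly geodesic
closed surfaces exist.

Here is an outline. We fix a cocompact Fuchsian group $\Lambda$, generated
by half-turns $x_1,\ldots,x_{24}$ whose product is trivial. It acts on the
frame bundle $Z$ of $M$. An action of $\Lambda$ on a finite set $Y$ of
frames which approximates this action yields a nearly geodesic surface of
genus at most $10\#Y+1$. It is not hard to find a set $Y$, of cardinality
comparable to $\vol M$, and involutions $X_i$ of $Y$ which approximate the
$x_i$. The difficulty is that the {\it defect} $X_1\cdots X_{24}$, although
it moves points only slightly, need not be the identity. Geometrically,
one obtains a surface with branch points.

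Deep in the thin part we avoid the difficulty by using exact pieces of
orbits. In the rest of $M$ we remove the defect in several stages. A
mirror symmetry allows us to write it as a product of involutions, and
these can be moved about by altering $X_1,X_2,X_3$. We move them into the
thick part, and then crowd them onto a small proportion of $Y$. We also
arrange that $X_{21},\ldots,X_{24}$ permute the classes of a partition of
$Y$ into sets of small diameter. A defect which preserves each class can
be cancelled by elementary covering space theory. The classes are much
too small for the actual defect to preserve them. To bridge this gap we
build $Y$ out of many slightly different quasi-Fuchsian deformations of
$\Lambda$, which link classes that are comparatively far apart.

Several ingredients have antecedents. The approximation of
volume-preserving maps by permutations goes back to Lax \cite{lax}. Bowen
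\cite{bowen} used finite models of this kind to perturb free groups into
lattices; in that setting there is no relation to satisfy. Approximate
actions of surface groups are treated as branched covers in \cite{llm}.
Our use of a mirror image was suggested by the doubling trick of
\cite{km}. Lemma \ref{fragment} adapts the displacement arguments of
Burago, Ivanov and Polterovich \cite{bip}, and Lemma \ref{absorb} rests on
a standard criterion for extending coverings of surfaces \cite{neumann}.

In Section \ref{thin section} we prove the two facts that we need about
thin parts, and in Section \ref{model section} we construct the
approximate actions. Section \ref{permutation section} contains three
lemmas about permutations, which are used in Section \ref{defect section}
to remove the defect. The theorems are proved in Section
\ref{surface section}.

Permutations act on the right, and $\sigma^\alpha$ means
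$\alpha^{-1}\sigma\alpha$. The identity counts as an involution. We write
$\#S$ for the number of elements of $S$. No constant in this paper depends
on $M$, and a constant is called {\it universal} if it depends on nothing
at all.

\section{Thin parts}\label{thin section}

\begin{notation}\label{frames}
Set $G={\rm PSL}_2({\mathbb C})$, and fix a point $o$ of a plane
$\HH^2\subset\HH^3$. Give $G$ a left-invariant Riemannian metric which is
also invariant under right multiplication by the stabilizer of $o$, and
for which $g\mapsto go$ is $1$-Lipschitz. Set $|g|=\dist(1,g)$, and let
$v_r$ denote the volume of a ball of radius $r$ in $G$.

If $M=\Gamma\backslash\HH^3$ has finite volume, we set
$Z=\Gamma\backslash G$. The volume of $Z$ is a universal multiple of
$\vol M$. Right multiplication by $g\in G$ preserves the volume on $Z$, and
its Lipschitz constant is bounded in terms of $|g|$.

Fix a number $\mu>0$ less than the Margulis constant. The {\it thin part}
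of $M$ consists of the points lying on an essential loop of length less
than $\mu$, and the {\it thick part} is its complement. Each component of
the preimage of the thin part in $\HH^3$ is a horoball or a {\it tube},
that is, a metric neighborhood of a geodesic. The {\it depth} of
$z=\Gamma g$ is the distance from $\Gamma go$ to the thick part. This is a
$1$-Lipschitz function on $Z$. We write $Z(D)$ for the compact set of
points of depth at most $D$.

An element of $G$ which is close enough to $1$ moves every point within
distance $D$ of $o$ by less than $\mu$. Hence there is a number
$\iota(D)>0$ such that, for every $z\in Z(D)$, the map $g\mapsto zg$ is
injective on the ball $|g|<\iota(D)$.
\end{notation}

\begin{para}\label{the group}
Consider a regular $24$-gon in $\HH^2$ with center $o$ and angles $\pi/12$,
and number its sides cyclically. Let $x_i\in G$ be the half-turn about the
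line perpendicular to $\HH^2$ through the midpoint of the $i$th side. By
Poincar\'e's polygon theorem, these elements generate a cocompact Fuchsian
group
$$\Lambda=\langle x_1,\ldots,x_{24}\mid
x_1^2=\cdots=x_{24}^2=x_1x_2\cdots x_{24}=1\rangle.$$
The words of even length form a surface group $\Lambda_0$ of genus $11$.
The element $x_ix_{i+1}$ is a translation along the line through two
consecutive midpoints. A non-empty product of fewer than $24$ consecutive
generators is non-trivial, since it takes one vertex of the polygon to
another.

Let $j\in G$ be the half-turn about the line through $o$ and the vertex
between sides $24$ and $1$. Then $jo=o$ and $jx_ij=x_{25-i}$.

We fix $b\ge3$ with $|x_i|<b$ for all $i$. A representation
$\rho:\Lambda\to G$ is {\it admissible} if $|\rho(x_i)|<b$ for all $i$ and
$\rho|\Lambda_0$ is quasi-Fuchsian. Every representation close enough to
the inclusion is admissible. The limit set of an admissible
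representation is a quasicircle, and so has area zero.
\end{para}

\begin{definition}\label{cluster}
Let $\rho$ be admissible and let $z\in Z$. If $z\in Z(b)$ we set
$S(z)=\{1\}$. Otherwise, $S(z)$ is the component of $1$ in the subgraph of
the Cayley graph of $\Lambda$ spanned by
$\{\lambda:z\rho(\lambda)\notin Z(b)\}$, regarded as a set of vertices. In
either case
$$S(z\rho(\lambda))=\lambda^{-1}S(z)\qquad\text{for }\lambda\in S(z).$$
\end{definition}

\begin{para}\label{limits}
Suppose that $T_1,T_2,\ldots$ are closed tubes or horoballs which contain
$o$, and whose boundaries lie within a bounded distance of $o$. Then a
subsequence converges, in the Hausdorff sense on compact sets, to a closed
tube, geodesic or horoball. The limit has at most two points at infinity.
\end{para}

\begin{lemma}\label{tails}
Let $\rho$ be admissible, and let $D$ and $\eta$ be positive. There is an
integer $N$ such that, for every $M$ and every unit ball $B\subset Z$
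centered in $Z(D)$,
$$\vol\{z\in B:\#S(z)>N\}\le\eta.$$
\end{lemma}

\begin{proof}
Suppose that for every $N\ge1$ there is a counterexample
$\Gamma_N\backslash G$. After conjugating $\Gamma_N$, we may take the ball
to be the image of the unit ball $B_0$ about $1\in G$. The set $A_N$ of
$g\in B_0$ with $\#S(\Gamma_Ng)>N$ has volume at least $\eta$.

If $g\in A_N$ then $\Gamma_Ng$ has depth greater than $b$. Hence $o$ and $go$
lie in the same component of the preimage of the thin part. Let $T_N$ be
its closure. Since $|\rho(x_i)|<b$, induction along paths in
$S(\Gamma_Ng)$ shows that $g\rho(\lambda)o\in T_N$ for all
$\lambda\in S(\Gamma_Ng)$. By \ref{limits} we may pass to a subsequence for
which the $T_N$ converge to a set $T$.

The elements of $B_0$ which lie in $A_N$ for infinitely many $N$ in this
subsequence form a set of volume at least $\eta$. For such an element $g$,
convexity of the $T_N$ shows that $T$ contains a ray from $go$ to a point
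of $g\Sigma$, where $\Sigma$ is the limit set of $\rho$. Thus $g\Sigma$
contains one of the points at infinity of $T$. There are at most two of
these, and $\Sigma$ has area zero, so this can happen only for a set of
$g$ of volume zero. This is a contradiction.
\end{proof}

\begin{lemma}\label{escape}
For every $D$ there is an integer $l$ such that, for every $M$ and every
$z\in Z(D)$, some word $\gamma$ of length at most $l$ in $x_1,x_2,x_3$
satisfies $z\gamma\in Z(b)$.
\end{lemma}

\begin{proof}
If not, then as in the last proof we obtain a sequence as in \ref{limits}
whose limit contains the orbit of $o$ under $\langle x_1,x_2,x_3\rangle$.
But $x_1x_2$ and $x_2x_3$ are translations with different axes, so this
orbit accumulates at more than two points at infinity.
\end{proof}

\section{Finite models}\label{model section}

\begin{definitions}\label{models}
Let $Y$ be a finite set equipped with a map $\phi:Y\to Z$, which need not
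be injective. When we speak of distances or depths in $Y$, or of the
points of $Y$ in a subset of $Z$, we refer to their images under $\phi$.

A permutation $\alpha$ of $Y$ is {\it $t$-close to} $g\in G$ if
$\dist(\phi(y\alpha),\phi(y)g)\le t$ for all $y$. It is {\it $t$-small} if
it is $t$-close to $1$. If $\alpha$ and $\beta$ are $t$-close to $g$ and $h$,
then $\alpha^{-1}$ and $\alpha\beta$ are $Ct$-close to $g^{-1}$ and $gh$, where
$C$ is bounded in terms of $|g|$ and $|h|$.

We call $Y$ {\it $(\delta,D)$-uniform}, with {\it density} $\nu>0$, if every
ball of radius $\delta$ centered in $Z(D)$ contains at least $\nu$ and at
most $4\nu$ points of $Y$.

A {\it model} is a non-empty set $Y$ as above, together with involutions
$X_1,\ldots,X_{24}$ of $Y$ and an admissible representation $\rho_y$ for each
$y\in Y$. Its {\it defect} is the permutation $\Delta=X_1\cdots X_{24}$. It
is {\it rigid beyond depth $D$} if
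$$\phi(yX_i)=\phi(y)\rho_y(x_i)\qquad\text{and}\qquad\rho_{yX_i}=\rho_y$$
for all $i$ and all $y$ of depth greater than $D$.

If $J$ is a finite right $\Lambda$-set, then $Y\times J$ is a model, in which
$\phi$ and $\rho_y$ depend only on the first coordinate and the $i$th
involution is $X_i\times x_i$. Its defect is $\Delta\times1$.
\end{definitions}

\begin{proposition}\label{sampling}
Let $\rho$ be admissible, let $D\ge30b$, and let $\delta>0$ be sufficiently
small in terms of $D$. Then for all $n$ sufficiently large in terms of
$\rho$, $D$ and $\delta$, every $M$ has a model $Y$, with $\rho_y=\rho$ for all
$y$, such that
\begin{enumerate}[(1)]
\item each $X_i$ is $\delta$-close to $\rho(x_i)$ and has no fixed point;
\item $Y$ is rigid beyond depth $5b$, and its defect is supported in
$Z(30b)$;
\item $Y$ is $(\delta,D)$-uniform with density $nv_\delta$; and
\item $\#Y\le2n\vol Z$, and the depths of the points of $Y$ are bounded in
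terms of $\rho$, $D$ and $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose, in this order, a number $\delta_1$ much smaller than $\delta$, a
number $\eta$ which is very small in terms of $\delta_1$, and the integer $N$
given by Lemma \ref{tails} for $\rho$, $D+1$ and $\eta$. We write $C_1$ for
constants which may depend on $\delta_1$ but not on $\eta$.

Partition $Z$ into the Voronoi regions of a maximal $\delta_1$-separated
set, and call these {\it tiles}. A tile contains a ball of radius
$\delta_1/2$ and has diameter at most $2\delta_1$. A unit ball meets at most
$C_1$ tiles.

Set $Z'=\{z:\#S(z)\le N\}$. Note that $Z'\subset Z((N+1)b)$. Divide $Z'$ into
finitely many classes according to the set $S(z)$ and the tiles containing
the points $z\rho(\lambda)$ and $z\rho(\lambda x_i)$, for $\lambda\in S(z)$ and
$1\le i\le24$. In each class $E$ choose a point $z_E$, and set $S_E=S(z_E)$.
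Let $Y'$ be the disjoint union, over all $E$, of
$\lfloor n\vol E/\#S_E\rfloor$ copies of $S_E$. On each copy set
$\phi(\lambda)=z_E\rho(\lambda)$. Then $\#Y'\le n\vol Z$.

By \ref{cluster} and the invariance of volume, every bounded Borel
function $f$ satisfies
$$\sum_E\frac1{\#S_E}\sum_{\lambda\in S_E}\int_Ef(z\rho(\lambda))\,dz
=\sum_{\lambda\in\Lambda}\int_{\{z\in Z':\,\lambda^{-1}\in S(z)\}}
\frac{f(z)}{\#S(z)}\,dz=\int_{Z'}f.$$
Suppose that $A$ is a Borel subset of a tile which meets $Z(D+1)$, and that
each set $E\rho(\lambda)$, for $\lambda\in S_E$, is contained in $A$ or is
disjoint from it. The number of these sets contained in $A$ is bounded in
terms of $N$ and $\delta_1$. Applying the identity to the characteristic
function of $A$, and using our choice of $N$, we find for large $n$ that
\begin{equation}\label{count}
n\vol A-2\eta n\le\#\{y\in Y':\phi(y)\in A\}\le n\vol A.
\end{equation}

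Now fix $i$. In each copy of $S_E$ we pair $\lambda$ with $\lambda x_i$
whenever both belong to $S_E$. We call such pairs {\it exact}. The points
not yet paired lie in $Z(2b)$. They are precisely the points which lie in
the sets
$$A(Q,Q')=\{z\in Q:z\rho(x_i)\in Q',\ x_i\notin S(z)\},$$
where $Q$ and $Q'$ are tiles. Right multiplication by $\rho(x_i)$ exchanges
$A(Q,Q')$ with $A(Q',Q)$, so these two sets have the same volume. By
(\ref{count}), we can pair the points of $Y'$ in the one with those in the
other, leaving at most $2\eta n$ unpaired. (If $Q=Q'$ we pair the points
among themselves.) After this a unit ball contains at most $C_1\eta n$
unpaired points.

Let $Y$ consist of two copies of $Y'$. The unpaired points now come in
twins $y,y^*$ with $\phi(y)=\phi(y^*)$. For each pair of twins choose points
$z_0=\phi(y),z_1,\ldots,z_k=\phi(y)\rho(x_i)$ of $Z(3b)$, with $k\le C_1$ and
with consecutive points at distance at most $\delta_1$. For $0\le s\le k$
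choose an existing pair $\{u_s,u_s'\}$ with $u_s$ in the tile of $z_s$. All
these pairs, for all the twins, may be chosen distinct. Indeed, at most
$C_1\eta n$ points in a given tile are unpaired or have been used, while by
(\ref{count}) the tile contains at least $(v_{\delta_1/2}-2\eta)n$ points.
Replace the chosen pairs by
$$\{y,u_0'\},\ \{u_0,u_1'\},\ \ldots,\ \{u_{k-1},u_k'\},\ \{u_k,y^*\}.$$
Every point is now paired. The resulting involution $X_i$ is
$C\delta_1$-close to $\rho(x_i)$ for a universal $C$, which gives (1).

All pairs containing a point of depth greater than $5b$ are exact. If $y$
has depth greater than $30b$, the path $y,yX_1,yX_1X_2,\ldots,y\Delta$
therefore stays in one copy of a set $S_E$, where it closes up. This proves
(2). Summing (\ref{count}) over tiles gives (3), and (4) is clear from the
construction.
\end{proof}

\section{Some results about permutations}\label{permutation section}

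Our first lemma allows the factors of a defect to be moved independently
of one another.

\begin{lemma}\label{push}
For all integers $k$ and $l$ there is a constant $C$ with the following
property. Let $t\le1/C$, and let $Y$ be a model in which $X_1,X_2,X_3$ are
$t$-close to $x_1,x_2,x_3$. Suppose that $\Delta=\sigma_1\cdots\sigma_k$, where
the $\sigma_i$ are $t$-small and supported in $Z(D)$. Let
$\gamma_1,\ldots,\gamma_k$ be words of length at most $l$ in $x_1,x_2,x_3$.
Then we can conjugate each of $X_1,X_2,X_3$ by a $Ct$-small permutation
supported in $Z(D+C)$ so that the defect becomes
$$\sigma_1^{\alpha_1}\cdots\sigma_k^{\alpha_k},$$
where $\alpha_i$ is a permutation $Ct$-close to $\gamma_i$.

Suppose in addition that $Y$ maps to a $\Lambda$-set $J$ in such a way that
each $X_i$ covers $x_i$ and each $\sigma_i$ covers the identity. Then the new
$X_i$ still cover the $x_i$, and $\alpha_i$ covers $\gamma_i$.
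\end{lemma}

\begin{proof}
Fix $i\le k$ and $s\in\{1,2,3\}$. Set $P=X_1\cdots X_s$,
$B=\sigma_1\cdots\sigma_{i-1}$ and $\tau=P^{-1}B\sigma_iB^{-1}P$. Replace each
of $X_1,\ldots,X_s$ by its image under $X\mapsto\tau X\tau^{-1}$. The defect
becomes
$$\tau P\tau^{-1}P^{-1}\Delta=\tau B\sigma_i^{-1}B^{-1}\Delta
=B\,\tau^B\,\sigma_{i+1}\cdots\sigma_k.$$
Thus $\sigma_i$ has been conjugated by $B^{-1}PB$, and the other factors are
unchanged. The permutation $B^{-1}PB$ is close to $p_s=x_1\cdots x_s$, and
$\tau$ is small, with errors bounded by a constant multiple of $t$. In the
presence of $J$, these two permutations cover $p_s$ and the identity.

We have $x_1=p_1$, $x_2=p_1p_2$ and $x_3=p_1p_2p_1p_3$. The lemma follows by
performing this operation at most $4kl$ times.
\end{proof}

\begin{para}\label{two involutions}
A cyclic permutation of a set is a product of two involutions of that set.
Hence a permutation of $Y$ whose orbits have diameter at most $t$ is a
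product of two $t$-small involutions, supported within its own support.
\end{para}

The point of the next lemma is that the number of factors in the
conclusion does not depend on $k$.

\begin{lemma}\label{fragment}
For all $k$, $D$ and $r>0$ there is a number $t>0$ with the following
property. Let $Y$ be $(\delta,D)$-uniform for some $\delta\le t$, and let $\pi$
be a permutation of $Y$. Suppose that either
\begin{enumerate}[(i)]
\item $\pi$ is a product of $k$ involutions which are $t$-small and
supported in $Z(D-1)$; or
\item $\pi$ is $t$-small and supported in $Z(D-1)$, the set $Y$ is the
disjoint union of two $\pi$-invariant sets $Y^+$ and $Y^-$, and these are
exchanged by an involution $R$ such that $\phi(yR)=\phi(y)j$ and
$\pi^R=\pi^{-1}$.
\end{enumerate}
Then $\pi$ is a product of eight $r$-small involutions supported in $Z(D)$.
\end{lemma}

\begin{proof}
Let $u$ be small in terms of $k$, $D$ and $r$; the number $t$ will be much
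smaller than $u$. Enumerate a maximal $u$-separated subset of $Z$, and assign
each point of $Z$ to the first member of this set within distance $u$ of it.
This partitions $Z$, and hence $Y$, into {\it blocks} of diameter at most
$2u$.

Call a point of $Y$ in $Z(D-1)$ {\it marginal} if it is within distance $t$
of a block other than its own. It then lies within $t$ of the sphere of
radius $u$ about a point of the separated set. Let $\nu$ be the density of
$Y$. By integrating over $z$ the number of points in the $\delta$-ball about
$z$, we see that a unit ball contains at most $C(u)\,t\nu/v_\delta$ marginal
points. In the same way, a ball of radius $u$ centered in $Z(D-1)$ contains
at least $v_{u/2}\nu/v_\delta$ points of $Y$. The ratio of these two bounds
tends to $0$ with $t$. This will justify choosing the disjoint copies below
one point at a time.

We shall use the following construction in both cases. Let $S_0,\ldots,S_N$
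be disjoint subsets of $Y$, each identified with a set $S$, and let
$F_0,\ldots,F_{N-1}$ be permutations of $S$. Let $e_s$ act as $F_s$ on $S_s$, as
$F_s^{-1}$ on $S_{s+1}$, and trivially elsewhere. If $\tau_s$ exchanges
corresponding points of $S_s$ and $S_{s+1}$, then $\tau_s$ and $\tau_se_s$ are
involutions. It follows that
$$e=(e_0e_2e_4\cdots)(e_1e_3e_5\cdots)$$
is a product of four involutions. Setting $F_N=1$, we find that $e$ acts as
$F_0$ on $S_0$, and as $F_{s-1}^{-1}F_s$ or $F_sF_{s-1}^{-1}$ on $S_s$ for $s\ge1$.

Assume (i). Each of the $k$ involutions is the product of one which
preserves every block and one which is supported on marginal points.
Moving the former to the left, we get $\pi=h\beta_1\cdots\beta_k$, where $h$
preserves every block, and each $\beta_i$ is conjugate, by a
block-preserving permutation, to an involution supported on marginal
points. The $\beta_i$ are $5u$-small and supported in $Z(D-1)$. Let $S=S_0$
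be the union of their supports. For small $t$ we can choose disjoint copies
$S_1,\ldots,S_k$ of $S$ in $Y-S$, with each copy of a point within distance $u$
of the original. Take $N=k$ and $F_s=\beta_1\cdots\beta_{k-s}$. Then $e$ acts as
$\beta_1\cdots\beta_k$ on $S_0$ and as an involution elsewhere. Hence
$\beta_1\cdots\beta_k$ is a product of five involutions. By
\ref{two involutions}, $h$ is a product of two. All of these are
$Cku$-small for a universal $C$.

Assume (ii). The permutation $\pi$ takes as many points of $Y^+$ into a given
block as it takes out. Hence there is a block-preserving permutation $h$ of
$Y^+$ which agrees with $\pi$ at each point that $\pi$ keeps in its block. On
$Y^+$ we then have $\pi=hF$, where $F$ is $3u$-small and is supported on a set
$S$ of marginal points. Extending $h$ and $F$ by the identity, we have
$$\pi=h\cdot F(F^{-1})^R\cdot(h^{-1})^R.$$
Join $1$ to $j$ by elements $j_0=1,j_1,\ldots,j_N=j$ of the stabilizer of $o$,
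with consecutive ones at distance at most $u$, and with $N$ depending only
on $u$. Right multiplication by $j_s$ preserves distance and depth. Set
$S_0=S$ and $S_N=SR$. For small $t$ we can choose the remaining disjoint
copies $S_s$ so that the copy of $y\in S$ lies within $u$ of $\phi(y)j_s$. Take
$F_s=F$ for all $s<N$. Then $e=F(F^{-1})^R$. So $\pi$ is a product of $2+4+2$
involutions, all $Cu$-small for a universal $C$.

In both cases the involutions are supported within distance $u$ of
$Z(D-1)$.
\end{proof}

\begin{lemma}\label{absorb}
Let $\ell:Y\to V$ be a map of finite sets whose fibers all have $m$ elements.
Let $T_1,\ldots,T_4$ be involutions of $Y$ which cover fixed-point-free
involutions of $V$. Let $h$ be a permutation of $Y$ which induces an even
permutation of every fiber. Then there are involutions $T_1',\ldots,T_4'$ of
$Y$, covering the same involutions of $V$, such that
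$T_1'T_2'T_3'T_4'=hT_1T_2T_3T_4$.
\end{lemma}

\begin{proof}
For each $v\in V$ take an oriented disk, with four disjoint boundary arcs
numbered in cyclic order and a marked point between arcs $4$ and $1$. Join
the $i$th arcs of the disks $v$ and $vT_i$ by a band, respecting
orientations. We obtain an oriented surface $F$. Starting from the marked
point $v$, its boundary runs along bands numbered $1,2,3,4$ and arrives at
the marked point $vT_1T_2T_3T_4$. A component of $F$ with $k$ disks has $2k$
bands and at most $k$ boundary curves. Its genus is therefore positive.

To choose involutions $T_i'$ covering the given involutions of $V$ is the
same as to choose a covering of $F$ whose fiber over each marked point $v$
is $\ell^{-1}(v)$. The product $T_1'T_2'T_3'T_4'$ describes transport along
$\partial F$ from each marked point to the next. Thus we must show that the
covering of $\partial F$ described by $hT_1T_2T_3T_4$ extends over $F$.

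Every even element of a symmetric group is a commutator \cite{ore}. By the
usual presentation of the fundamental group, it follows that a covering of
the boundary of a connected oriented surface of positive genus extends if
and only if the signs of its monodromies have product $1$. On each
component of $F$, this condition holds for the covering described by
$T_1T_2T_3T_4$. Multiplication by $h$ changes none of the signs.
\end{proof}

\section{Removing the defect}\label{defect section}

\begin{proposition}\label{exact}
There is a universal constant $D^*$ with the following property. For every
$\eps_0>0$ there is a constant $C$ such that every $M$ has a model $Y$ for
which
\begin{enumerate}[(1)]
\item the defect is trivial;
\item $X_i$ is $\eps_0$-close to $x_i$, and $\dist(\rho_y(x_i),x_i)\le\eps_0$,
for all $i$ and $y$;
\item $Y$ is rigid beyond depth $D^*$; and
\item $\#Y\le C\vol M$ and $\phi(Y)\subset Z(C)$.
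\end{enumerate}
\end{proposition}

\begin{proof}
Set
$$w_1=1,\qquad w_2=x_5x_6,\qquad w_3=x_5x_6x_7x_8,\qquad
w_4=x_5x_6\cdots x_{10}.$$
In any model, $U_k$ will denote the corresponding word in the $X_i$. Since
$\Lambda$ is residually finite, it has a finite quotient $J$ in which
$w_1,\ldots,w_4$ are distinct, and in which $g=x_1x_2$ has order
$L>\max(32,64/c_0)$. Here $c_0$ is a universal constant, independent of $J$,
which will be defined in Step 4. We let $\Lambda$ act on $J$ by right
multiplication, and we set $D=(2L+40)b$. Thus $J$, $L$ and $D$ are universal.

An element of $G$ close to $x_ix_{i+1}$ is loxodromic, and is the product of
half-turns, close to $x_i$ and $x_{i+1}$, about two lines perpendicular to its
axis. We apply this for $i=5,7,9,11$. For $\xi=(\xi_1,\xi_2)$ close to the
identity in $G\times G$, we obtain a representation $\rho_\xi$ of $\Lambda$
which fixes $x_i$ unless $5\le i\le12$, and which satisfies
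\begin{equation}\label{deformation}
\rho_\xi(w_2)=w_2\xi_1,\qquad\rho_\xi(w_3)=w_3,\qquad\rho_\xi(w_4)=w_4\xi_2.
\end{equation}
The formula $\rho_\xi^*(x_i)=j\rho_\xi(x_{25-i})j$ defines another
representation, which fixes $x_i$ unless $13\le i\le20$. Both tend to the
inclusion as $\xi$ tends to the identity. Fix a small $\eps<\iota(D)/4$ such
that, when $|\xi_1|,|\xi_2|\le\eps$, both representations are admissible and
take each $x_i$ to within $\eps_0/2$ of $x_i$.

The construction will depend on a number $\delta$, much smaller than $\eps$.
We call a permutation {\it tiny} if it is $t$-small for a number $t$ which is
independent of $M$ and tends to $0$ with $\delta$.

{\bf Step 1. The initial model.}
Let $\Xi$ be a maximal $\delta$-separated subset of the ball of radius $\eps$
about $1\in G$. For each $\xi\in\Xi^2$ let $Y_\xi$ be the model given by
Proposition \ref{sampling} for $\rho_\xi$, $D$ and $\delta$. We use the same $n$
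for all $\xi$. Let $Y^+$ be the disjoint union of the $Y_\xi$. Let $Y^-$ be a
second copy of this set, with $\phi(y)$ replaced by $\phi(y)j$, with $X_i$
replaced by $X_{25-i}$, and with $\rho_\xi$ replaced by $\rho_\xi^*$. The defect
of $Y^-$ is the inverse of that of $Y^+$.

The model $V=Y^+\sqcup Y^-$ is $(\delta,D)$-uniform with density
$\nu=2(\#\Xi)^2nv_\delta$. Its defect $\Delta_V$ is tiny and is supported in
$Z(30b)$. By Lemma \ref{fragment}(ii), $\Delta_V$ is a product of eight tiny
involutions supported in $Z(D)$.

{\bf Step 2. Labels.}
There is a universal constant $K$ such that, for $u\in V$, $z\in Z$ and
$1\le k\le4$,
\begin{equation}\label{lipschitz}
\dist(\phi(u),z)\le\delta\quad\Longrightarrow\quad
\dist(\phi(uU_k),z\rho_u(w_k))<(K-1)\delta.
\end{equation}
Partition $Z$ into the Voronoi regions of a maximal $2K\delta$-separated set.
Those whose centers lie in $Z(D-1)$ will be called {\it cells}. A cell $Q$
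contains the open $K\delta$-ball about its center and has diameter at most
$4K\delta$. Hence the set $V_Q$ of points of $V$ in $Q$ satisfies
$\nu\le\#V_Q\le c_1\nu$, with $c_1$ universal. Set $q=\lfloor c_1\nu\rfloor!$,
and for each cell choose a map $f_Q$ of $\{1,\ldots,q\}$ onto $V_Q$ whose fibers
have equal cardinality.

Let $I$ be the set of functions $\omega:J\to\{1,\ldots,q\}$, on which $\Lambda$
acts by $(\omega\lambda)(e)=\omega(\lambda e)$. Define the {\it label} of a point
of the model $V\times I$ by
$$\ell(u,\omega)=\begin{cases}
f_Q(\omega(1))&\text{if $u$ lies in a cell $Q$,}\\
u&\text{otherwise.}\end{cases}$$
Each $v\in V$ is the label of exactly $\#I$ points, and these lie within
$4K\delta$ of $v$. Choose a permutation $\kappa$ of $V\times I$, trivial outside
the cells, which takes $\ell^{-1}(v)$ onto $\{v\}\times I$ for every $v$. For
$21\le i\le24$ we replace $X_i$ by $\kappa X_i\kappa^{-1}$. These four
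involutions now cover, by way of $\ell$, the corresponding fixed-point-free
involutions of $V$. They will not be altered again until Step 5.

With $P=X_1\cdots X_{20}$, the defect has become
$$(P\kappa P^{-1})\,(\Delta_V\times1)\,\kappa^{-1}.$$
All our representations agree on $x_1\cdots x_{20}$, so $P$ is close to this
element, with error a universal multiple of $\delta$. Since $\kappa$ preserves
each cell, \ref{two involutions} shows that the defect is a product of
twelve tiny involutions supported in $Z(2D)$.

{\bf Step 3. Making the defect sparse.}
Let $l$ be given by Lemma \ref{escape} for depth $2D$. To each transposition
in each of the twelve involutions, assign a word of length at most $l$ in
$x_1,x_2,x_3$ which takes one of its two points into $Z(b)$. Group the
transpositions of each involution according to their words, and apply
Lemma \ref{push}. The defect becomes a product of a universally bounded
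number of tiny involutions supported in $Z(b+1)$.

We now pass to the model $Y=(V\times I)\times J$, with labels depending only
on the first factor. Each label is carried by exactly $m=\#I\cdot\#J$ points.
Choose $J_0\subset J$ so that $J$ is the disjoint union of the sets $J_0g^s$,
for $0\le s<L$. Write each factor of the defect as the product of its
restrictions to the sets $V\times I\times J_0g^s$, and apply Lemma \ref{push}
with the words $g^{-s}$. The defect becomes a product of a universally
bounded number of tiny involutions. These preserve the $J$-coordinate, and
are supported in $V\times I\times J_0$ and in $Z((2L+1)b+2)$.

Apply Lemma \ref{fragment}(i) to each set $V\times I\times\{e\}$, for
$e\in J_0$. This reduces the number of factors to eight, and increases the
bound on depth by $1$. Then apply Lemma \ref{push} to these eight factors,
with the words $1,g,\ldots,g^7$. Their supports become disjoint, so that the
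defect $\Delta$ is now a tiny involution.

Set $B=X_1X_2X_3X_4$ and $\sigma=\Delta^B$. Then $\sigma$ is a tiny involution,
supported in $Z(D-10b)$ and in a set $V\times I\times J'$ with
$\#J'=8\#J/L$. Only $X_1$, $X_2$ and $X_3$ have been altered in this step. In
particular, the $U_k$ still act coordinatewise on $V\times I\times J$.

{\bf Step 4. Factoring $\sigma$.}
We claim that
\begin{equation}\label{four factors}
\sigma=\tau_1\tau_2\tau_3\tau_4,\qquad\text{where}\quad
\ell(y\tau_kU_k)=\ell(yU_k)\quad\text{for all }y\in Y.
\end{equation}

Choose disjoint subsets $J_1$ and $J_3$ of $J-J'$, each with at least $\#J/4$
elements. For $k\in\{1,3\}$ and labels $p,v,v'$, set
$$\Omega_k(p,v,v')=\{a\in V\times I\times J_k:
\ell(aU_k)=p,\ \ell(aU_2)=v,\ \ell(aU_4)=v'\}.$$

Let $(y\ y')$ be a transposition of $\sigma$. Let $\calp$ be the set of pairs
$(v,v')\in V\times V$ such that $v$ and $v'$ lie in cells whose centers are
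within $\eps/2$ of $\phi(y)w_2$ and $\phi(y)w_4$ respectively. Comparing volumes
of small balls in the six-dimensional group $G$, we get
$$\#\calp\ge c_2\nu^2(\eps/\delta)^{12},\qquad
(\#\Xi)^2\le c_3(\eps/\delta)^{12},$$
where $c_2$ and $c_3$ depend only on $K$ and the metric on $G$. Set
$c_0=c_2/(8c_1^3c_3)$. We shall show that
\begin{equation}\label{supply}
\#\Omega_k(p,v,v')\ge\max(4,\ c_0m/\#\calp)
\end{equation}
whenever $k\in\{1,3\}$, $p\in\{\ell(yU_k),\ell(y'U_k)\}$ and $(v,v')\in\calp$.

Let $z\in Z$ be the point for which $zw_k$ is the center of the cell of $p$.
All our representations fix $w_1$ and $w_3$, and $\sigma$ is tiny, so
$\dist(z,\phi(y))$ tends to $0$ with $\delta$. For small $\delta$, the centers of
the cells of $v$ and $v'$ are therefore within $\eps$ of $zw_2$ and $zw_4$. Hence
they are within $\delta$ of $zw_2\xi_1$ and $zw_4\xi_2$ for some $\xi\in\Xi^2$.
There are at least $nv_\delta=\nu/(2(\#\Xi)^2)$ points $u\in Y_\xi$ within $\delta$
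of $z$. For each of them, by (\ref{deformation}) and (\ref{lipschitz}), the
points $uU_k$, $uU_2$ and $uU_4$ lie in the cells of $p$, $v$ and $v'$.

For such a point $u$, the three conditions on the labels of $(u,\omega,e)$ are
conditions on $\omega(w_k)$, $\omega(w_2)$ and $\omega(w_4)$. These are distinct
coordinates of $\omega$. So the conditions hold for a proportion at least
$(c_1\nu)^{-3}$ of the elements of $I$, and
$$\#\Omega_k(p,v,v')\ge\frac{\nu}{2(\#\Xi)^2}\cdot\frac1{(c_1\nu)^3}\cdot
\frac m4\ge\frac{c_0m}{\#\calp}.$$
The left side is also a multiple of $\#J_k\ge4$. This proves (\ref{supply}).

We now take the transpositions $(y\ y')$ of $\sigma$ in turn. For each we
select a pair $(v,v')\in\calp$ and four points
$$\begin{aligned}
a&\in\Omega_1(\ell(y),v,v'),&\qquad a'&\in\Omega_1(\ell(y'),v,v'),\\
c&\in\Omega_3(\ell(yU_3),v,v'),& c'&\in\Omega_3(\ell(y'U_3),v,v'),
\end{aligned}$$
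distinct from one another and from all points selected before. To see that
this is possible, fix $k$ and $p$. One point of the union of the sets
$\Omega_k(p,v,v')$ is selected for each $y$ in the support of $\sigma$ with
$\ell(yU_k)=p$, and no others are. There are at most $8m/L$ such $y$. As
$(v,v')$ varies, the sets $\Omega_k(p,v,v')$ are disjoint. By (\ref{supply}),
there are therefore at most $16\#\calp/(c_0L)$ pairs in $\calp$ for which half
or more of this set has been selected. We have four choices of $(k,p)$ to
consider, and $L>64/c_0$. So for some pair in $\calp$, each of the four sets
still has at least two points available, as required.

The selected points lie outside the support of $\sigma$, and we have
$$(y\ y')=\big[(y\ a)(y'\ a')\big]\,\big[(a\ c')(a'\ c)\big]\,
\big[(y\ c)(y'\ c')\big]\,\big[(a\ c'\ a'\ c)\big].$$
The $k$th bracket preserves the function $y\mapsto\ell(yU_k)$. The six-point
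sets belonging to different transpositions are disjoint. We obtain
(\ref{four factors}) by letting $\tau_k$ be the product of all the $k$th
brackets.

{\bf Step 5. Cancelling the defect.}
By (\ref{four factors}), the permutations $h_k=U_k^{-1}\tau_kU_k$ preserve
labels. They are therefore $4K\delta$-small, and by construction they are
supported in $Z(D)$. We have
\begin{equation}\label{inserted}
B\,h_1X_5X_6\,h_2X_7X_8\,h_3X_9X_{10}\,h_4X_{11}\cdots X_{24}
=B\sigma B^{-1}\Delta=\Delta^2=1.
\end{equation}
Set $h=h_1h_2h_3h_4$. For $5\le i\le20$ replace $X_i$ by $H_iX_iH_i^{-1}$, where
$$H_5=H_6=h_1,\quad H_7=H_8=h_1h_2,\quad H_9=H_{10}=h_1h_2h_3,\quad
H_{11}=\cdots=H_{20}=h.$$
In terms of the new involutions, (\ref{inserted}) reads
$$X_1\cdots X_{20}\cdot hX_{21}X_{22}X_{23}X_{24}=1.$$
Replace $Y$ by two copies of itself, with the same labels on both. Then $h$
is even on each fiber of $\ell$. By Lemma \ref{absorb} we may replace
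$X_{21},\ldots,X_{24}$ by involutions which have the same effect on labels and
whose product is $hX_{21}X_{22}X_{23}X_{24}$. The defect is now trivial.

Each $X_i$ has been changed only by multiplication by a bounded number of
tiny permutations. Hence (2) holds once $\delta$ is small enough, and we now
fix $\delta$. All the conjugations were by permutations supported at
universally bounded depth, and the final use of Lemma \ref{absorb} does not
change the effect of any $X_i$ on labels. Outside the cells, the label of a
point $y$ determines $\phi(y)$ and $\rho_y$. Since $V$ is rigid beyond depth
$5b$, we obtain (3). Finally,
$$\#Y=2m\,\#V\le8m(\#\Xi)^2n\vol Z,$$
and none of $m$, $\Xi$ and $n$ depends on $M$. With Proposition
\ref{sampling}(4), this gives (4).
\end{proof}

\section{Immersing surfaces}\label{surface section}

\begin{proof}[Proof of Theorem \ref{geometric}]
Let $\eps_0$ be small in terms of $\theta$, and let $Y$ be the model given by
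Proposition \ref{exact}. Since its defect is trivial, the $X_i$ define an
action of $\Lambda$ on $Y$. For each $y$ and $i$, choose $\alpha(y,x_i)\in G$
within $\eps_0$ of $x_i$ so that
$$\phi(y)\alpha(y,x_i)=\phi(yX_i).$$
If $y$ has depth greater than $D^*$, we take $\alpha(y,x_i)=\rho_y(x_i)$.

Consider the closed path in $Y$ which starts at $y$ and spells one of the
defining relators of $\Lambda$. We claim that the product of the elements
$\alpha$ along this path is trivial. If all its vertices have depth greater
than $D^*$, then by rigidity the product is the image of the relator under
$\rho_y$. Otherwise $y$ has depth at most $D^*+25b$. The product fixes
$\phi(y)$, and its distance from $1$ is at most a universal multiple of
$\eps_0$. For small $\eps_0$ this is less than $\iota(D^*+25b)$, and the claim
follows from \ref{frames}.

Hence $\alpha$ extends to a map $Y\times\Lambda\to G$ such that
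$$\alpha(y,\lambda\lambda')=\alpha(y,\lambda)\alpha(y\lambda,\lambda'),\qquad
\phi(y)\alpha(y,\lambda)=\phi(y\lambda).$$
Fix $y_0\in Y$, write $\phi(y_0)=\Gamma g_0$, and set
$u(\lambda)=g_0\alpha(y_0,\lambda)$. Let $\Lambda'$ be the stabilizer of $y_0$ in
$\Lambda_0$. Then $\psi(\lambda)=u(\lambda)g_0^{-1}$ defines a homomorphism
$\psi:\Lambda'\to\Gamma$, and $u(\lambda'\lambda)=\psi(\lambda')u(\lambda)$ for
$\lambda'\in\Lambda'$ and $\lambda\in\Lambda$.

Choose a smooth, compactly supported function $\chi\ge0$ on $\HH^2$ whose
translates under $\Lambda$ have sum $1$. Regard $\HH^3$ as a hyperboloid in
Minkowski space. For $p\in\HH^2$, let $f(p)\in\HH^3$ be the positive multiple
of
$$\sum_{\lambda\in\Lambda}\chi(\lambda^{-1}p)\;u(\lambda)\lambda^{-1}p$$
which lies on the hyperboloid. The map $f$ is smooth and $\psi$-equivariant.
For any $\lambda_0\in\Lambda$, the point $u(\lambda_0)^{-1}f(\lambda_0p)$ is a
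multiple of
$$\sum_{\lambda\in\Lambda}\chi(\lambda^{-1}p)\;
\alpha(y_0\lambda_0,\lambda)\lambda^{-1}p.$$
For $p$ near the fundamental polygon, only a fixed finite set of $\lambda$
contributes to this sum. For those $\lambda$, the element
$\alpha(y_0\lambda_0,\lambda)\lambda^{-1}$ is within a universal multiple of
$\eps_0$ of the identity. So on each translate of the polygon, $f$ is
$C^2$-close to a totally geodesic isometric embedding, with an error that
tends to $0$ with $\eps_0$, uniformly in $M$.

For small $\eps_0$ it follows that $f$ is an immersion whose principal
curvatures are less than $\theta$ in absolute value. It induces an immersion
$\Lambda'\backslash\HH^2\to M$, whose image lies within a universally bounded
distance of the projection of $\phi(Y)$. The index of $\Lambda'$ in $\Lambda_0$ is
at most $\#Y$, so the genus lies between $11$ and $11\#Y$. The theorem now
follows from Proposition \ref{exact}(4).
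\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{geometric} with $\theta=1/2$. A closed geodesic of the
surface, in the induced metric, lifts to a path in $\HH^3$ of geodesic
curvature less than $1$. Such a path cannot close up. Hence the immersion is
$\pi_1$-injective.
\end{proof}

\section{An example}\label{example section}

We conclude by showing that no sublinear function of the volume can serve
in Theorem \ref{main}.

\begin{proposition}\label{example}
There are a constant $c>0$ and closed hyperbolic $3$-manifolds $M_n$ such
that $\vol M_n\to\infty$ and $\sysg M_n\ge c\vol M_n$.
\end{proposition}

\begin{proof}
Let $H$ be a handlebody of genus $2$, and let $\mathfrak m$ be a complete
marking of $\partial H$. Let $f$ be a pseudo-Anosov homeomorphism of
$\partial H$ whose stable and unstable laminations lie in the Masur domain.
Define $M_n$ by gluing $H$ to its mirror image by $f^n$.

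We use the main theorem of Brock, Minsky, Namazi and Souto \cite{bmns}. It
states that for a finite collection of decorated manifolds and a number
$R$, every gluing with $R$-bounded combinatorics and sufficiently large
heights is hyperbolic, and is bilipschitz to an explicit model with a
uniform constant. In our case the height is the distance
$d(\mathfrak m,f^n\mathfrak m)$ in the curve complex, which tends to infinity.
Bounded combinatorics means that the projections of $\mathfrak m$ and
$f^{\pm n}\mathfrak m$ to every proper essential subsurface are at distance at
most $R$, and that
$$d(\mathfrak m,f^{\pm n}\mathfrak m)\le d(\mathcal D,f^{\pm n}\mathfrak m)+R,$$
where $\mathcal D$ is the set of meridians. For a suitable $R$ independent of
$n$, the first condition holds because $f$ is pseudo-Anosov. The second holds
because $\mathcal D$ is quasiconvex and does not accumulate at the two
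laminations; see \cite[Section 2]{bmns}.

The model consists of two handlebodies with fixed metrics, joined by a
product region modelled on the universal curve over a Teichm\"uller
geodesic segment. This segment stays in a fixed thick part, and its length
$L_n$ tends to infinity. Consequently, for large $n$, the injectivity radius
of $M_n$ is bounded below, and both $\vol M_n$ and the distance between the
two handlebodies are comparable to $L_n$.

A $\pi_1$-injective map of a closed surface of genus $g\ge2$ into $M_n$ is
homotopic to a pleated surface \cite[Chapter 8]{thurston}, which is
$1$-Lipschitz for some hyperbolic metric on the surface. The injectivity
radius of this metric is at least that of $M_n$, and its area is $4\pi(g-1)$.
Its diameter is therefore at most a constant multiple of $g$. The complement
of either handlebody has free fundamental group, so the pleated surface
meets both of them. Hence $g$ is at least a constant multiple of $L_n$.
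\end{proof}

\end{document}
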